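\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[headings]{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
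\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Nyg}{\mathcal N}
\newcommand{\m}{\mathfrak m}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Syn}{\mathrm{Syn}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\geo}{\mathrm{geo}}
\newcommand{\proj}{\mathrm{proj}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\MS}{\mathrm{MS}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\HZ}{\mathrm H\Z}
\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}

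\begin{document}

\title{Tame motives and prismatic $F$-gauges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a perfect field of characteristic~$p$, or a complete discrete valuation ring of mixed characteristic $(0,p)$ with perfect residue field.
We embed the perfect prismatic $F$-gauges on~$R$ fully faithfully into the $p$-complete $\A^1$-invariant motives for the tame topology.
They generate the same subcategory as the Tate twists of smooth projective $R$-schemes.
This is an analogue at~$p$ of the rigidity theorem for \'etale motives, and its proof uses no resolution of singularities.
If $R$ is a field over which every function field has a smooth projective model, then all $p$-complete tame motives are $F$-gauges.
On the way we prove homotopy invariance and purity for tame motivic cohomology over~$R$.
\end{abstract}

\maketitle
\tableofcontents

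\section{Introduction}

Let $k$ be a perfect field of characteristic $p>0$.
For a prime $\ell\ne p$, the rigidity theorem of Suslin and Voevodsky identifies $\ell$-complete \'etale motives over~$k$ with $\ell$-complete complexes of Galois modules (see \cite{Voe00}, and \cite{Ayo14}, \cite{CD16} for other bases).
At~$p$ nothing survives, because the Artin--Schreier sequence makes $p$ invertible on \'etale motives.
The tame topology of H\"ubner and Schmidt (\cite{Hue21}, \cite{HS21}) is meant to repair defects of this kind.
It leaves cohomology with coefficients prime to~$p$ unchanged, but it excludes the Artin--Schreier coverings of the affine line.
The sheaves $\Omega^{n,+}$ of \cite{Hue20} were introduced for one step of this programme, tame purity for the logarithmic de Rham sheaves~$\nu(n)$.
Behind purity lies a larger question: is there a rigidity theorem for the $p$-part of tame motives, and what replaces the Galois modules in it?

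We show that they are replaced by prismatic $F$-gauges, also in mixed characteristic.
Throughout, $R$ is either~$k$ or a complete discrete valuation ring~$\cO_K$ with residue field~$k$ and fraction field~$K$ of characteristic zero.
We put $B=\Spec R$, write $\Sm$ for the smooth separated $B$-schemes of finite type, and understand tameness relative to~$B$.

The first task is to control the tame hypercohomology $\RG_t(X,\Z/p^m(n))$ of the motivic complexes.
For $R=k$ we have $\Z/p(n)=\nu(n)[-n]$.
In this case, assuming resolution of singularities, Koubaa \cite{Kou24} proved purity and Merici \cite{Mer24} showed that the theory is represented by the unit of tame motives.
A comparison with tame de Rham--Witt cohomology is given in \cite{MRS26}.
Versions in mixed characteristic are proposed in \cite{Lue24} and in the introduction of \cite{Mer24}.
In Sections~\ref{sec:curves}--\ref{sec:motives} we obtain the following.

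\begin{theorem}\label{intro:coh}
Let $X\in\Sm$ and $m\ge1$.
\begin{enumerate}
\item For $n\ge0$ we have $\RG_t(X,\Z/p^m(n))\cong\RG_t(\A^1_X,\Z/p^m(n))$.
\item For a closed subscheme $Z\subseteq X$, smooth over~$B$ and of codimension $c\le n$,
\[
\RG_{t,Z}(X,\Z/p^m(n))\cong\RG_t(Z,\Z/p^m(n-c))[-2c].
\]
\end{enumerate}
\end{theorem}

The proof takes place on discretely ringed adic spaces.
There the projective line has cohomological dimension one at points of residue characteristic~$p$, and this yields the projective bundle formula.
We pass to the affine line by Gabber's presentation lemma.
This way of avoiding resolution is borrowed from the work of Elmanto and Morrow on the cdh topology \cite{EM23}.

The remaining sections concern the $p$-complete category $\DM_t(R)^\wedge_p$ of tame motives (Definition~\ref{def:DM}).
We compare it with complexes on the stack $R^\Syn$ of Drinfeld \cite{Dri20} and Bhatt--Lurie \cite{Bha22}.
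These are the prismatic $F$-gauges; for $R=k$ they go back to Fontaine and Jannsen \cite{FJ21}.
Each $X\in\Sm$ has a tame motive $M(X)$ and an $F$-gauge $\cH(X)$.
Our main theorem (Theorem~\ref{main}) reads as follows.

\begin{theorem}\label{intro:main}
\leavevmode
\begin{enumerate}
\item There is a fully faithful, colimit preserving, symmetric monoidal functor
\[
\Ind(\Perf(R^\Syn))^\wedge_p\longrightarrow\DM_t(R)^\wedge_p
\]
sending $\cH(X)$ to $M(X)^\vee$ for $X$ smooth and projective over~$R$.
Its image is the localizing subcategory generated by the Tate twists of these motives.
For $R=k$ its source is the category $D(k^\Syn)$ of all $F$-gauges.
\item If every finitely generated field over~$k$ has a smooth projective model, then
\[
\DM_t(k)^\wedge_p\simeq D(k^\Syn).
\]
\end{enumerate}
\end{theorem}

Part (1) is unconditional.
It gives a definition of $F$-gauges in terms of algebraic cycles, the affine line and tame coverings alone.
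It implies, for instance, that every lattice in a crystalline representation of~$G_K$ is a $p$-complete tame motive (Corollary~\ref{consequences}).
Part (2) is conditional on a weak form of resolution of singularities.
Resolution has been announced in \cite{Ano26}; we have not checked that work and do not use it.

The image is determined in Section~\ref{sec:generation}, by showing that smooth projective schemes generate all $F$-gauges.
In characteristic~$p$ this step, and the idea of using a supersingular elliptic curve for it, can be found in the work of Carmeli and Feng \cite{CF25}.
They describe $F$-gauges as modules over syntomic cohomology in the non-$\A^1$-invariant motivic spectra of Annala, Hoyois and Iwasa (\cite{AHI24}, \cite{AHI25}).
We use the same category in Section~\ref{sec:realization} as a bridge between the two sides.

All categories are $\infty$-categories, $\Hom$ denotes the mapping spectrum, and $N/a$ is the cone of multiplication by~$a$.

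\section{Tame cohomology of relative curves}\label{sec:curves}

The geometric input for Theorem~\ref{intro:coh} is a bound on cohomological dimension.
We first recall the two forms of the tame site.

For a morphism $X\to S$, a point of $\Spa(X,S)$ consists of a point $x\in X$, a valuation ring~$V$ of $k(x)$, and a compatible morphism $\Spec V\to S$.
The objects of the site $(X/S)_t$ are the \'etale $X$-schemes.
A family $(U_i\to U)$ is a covering if every point of $\Spa(U,S)$ has a preimage in some $\Spa(U_i,S)$ with tame residue field extension.
The adic site $\Spa(X,S)_t$ is generated by the spaces $\Spa(U,T)$, with $U$ \'etale over~$X$ and $T$ of finite type over~$S$, and its coverings are defined by the same condition.
If $X$ is separated and of finite type over~$S$, the objects with $U$ open in~$T$ form a basis (compare the strict affinoids of \cite{Hue20}, \S\,4.2).
This is the description used in \cite{MRS26}.
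There are morphisms of topoi
\[
X_\et\overset{\alpha}{\longrightarrow}\Spa(X,S)_t\overset{\lambda}{\longrightarrow}(X/S)_t .
\]
We use the following facts, for quasi-compact and quasi-separated schemes.

\begin{itemize}
\item[(T1)] The stalks at the tame localizations $\xi=(A,A^+)$ of the objects of $\Spa(X,S)_t$ form a conservative family.
Here $A$ is a henselian local ring, ind-\'etale over~$X$, and $A^+$ is the preimage of a strictly henselian valuation ring of~$A/\m_A$.
Tame cohomology commutes with filtered colimits of sheaves and with limits along affine morphisms.
In particular, for $\pi\colon Y\to X$,
\[
(R^q\pi_*F)_\xi=H^q(\Spa(Y_A,A^+)_t,F).
\]
See \cite{Hue21}, \S\S\,5--6, \cite{HS21}, \S\,4, and \cite{MRS26}, \S\S\,2--5.
\item[(T2)] If $X$ is separated and of finite type over~$B$, then $\lambda^*$ preserves the cohomology of every abelian sheaf on $(X/B)_t$ (\cite{HS21}, \S\,14 for $R=k$; \cite{MRS26}, Theorem~4 in general).
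\item[(T3)] If $X$ is projective over~$B$, the cohomology of a sheaf on $(X/B)_t$ equals the \'etale cohomology of its \'etale sheafification (\cite{HS21}, Proposition~8.2).
\item[(T4)] Let $Y$ be a quasi-compact open subscheme of a proper $S$-scheme, and let $\bar Y$ run through the blowups of the latter with finitely presented centre outside~$Y$.
Consider $\mathrm{sp}\colon\Spa(Y,S)_t\to\lim\bar Y_\et$.
The stalk of $R^q\mathrm{sp}_*F$ at a geometric point~$z$ is $H^q(G,F_\xi)$, where $\xi$ lies over~$z$ and $G$ is its tame inertia group.
Indeed, the localization at~$z$ is a strictly henselian local Huber pair, and its tame coverings are refined by finite tame Galois coverings.
See \cite{Tem11}, \cite{Hue21}, Proposition~8.5, and \cite{MRS26}, \S\S\,5 and~7.
\end{itemize}

\begin{lemma}\label{special_fibre}
In {\rm(T4)} let $S$ be henselian local, with closed point~$s$ of characteristic~$p$, and let $F$ be killed by a power of~$p$.
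Write $F_{\bar Y}$ for its direct image on $\bar Y_\et$.
Then
\[
H^q(\Spa(Y,S)_t,F)\cong\colim_{\bar Y}H^q_\et(\bar Y_s,F_{\bar Y}).
\]
\end{lemma}

\begin{proof}
Apply proper base change to each $\bar Y$ and pass to the limit.
This identifies the left hand side with the cohomology of the restriction of $R\mathrm{sp}_*F$ to $\lim(\bar Y_s)_\et$.
At the points of this topos the group~$G$ has order prime to~$p$.
So the restriction of $R^q\mathrm{sp}_*F$ vanishes for $q>0$.
\end{proof}

A scheme of finite type and dimension~$d$ over a field of characteristic~$p$ has $p$-cohomological dimension at most $d+1$, and at most~$d$ if the field is separably closed (\cite{SGA4}, Exp.~X, \S\,5).
Together with (T2) this gives the following.

\begin{corollary}\label{finite_cd}
For $X\in\Sm$, a sheaf on $(X/B)_t$ killed by a power of~$p$ has no cohomology in degrees greater than $\dim X+1$.
\end{corollary}

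\begin{proposition}\label{curves}
Let $X\in\Sm$ and let $\xi=(A,A^+)$ be as in {\rm(T1)}, with $A^+$ of residue characteristic~$p$.
Suppose that $Y=\P^1_X$, or that $Y=\A^1_X$ and $A$ is a field or a discrete valuation ring.
Let $\pi\colon Y\to X$ be the projection.
Then $(R^q\pi_*F)_\xi=0$ for $q\ge2$ and every sheaf~$F$ on $\Spa(Y,B)_t$ killed by~$p$.
\end{proposition}

\begin{proof}
The valuation ring $V=A^+/\m_A$ has finite rank, so $A=A^+[1/f]$ for some~$f$.
Thus $Y_A$ is a quasi-compact open subscheme of $\P^1_{A^+}$.
The blowups~$\bar Y$ in which $Y_A$ is schematically dense are cofinal, and the residue field of~$A^+$ is separably closed.
By Lemma~\ref{special_fibre} it suffices to show that the closed fibre of such a~$\bar Y$ has dimension at most one.
Recall that for a flat scheme of finite type over a valuation ring, the dimension of the closed fibre is at most that of the generic fibre (\cite{EGA}, 14.3.10).

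In the second case $A^+$ is itself a valuation ring.
The scheme $\bar Y$ is flat over it and has generic fibre of dimension one, so we are done.

In the first case $\cO_{\bar Y}$ has no $f$-torsion.
Since $\m_A=f\m_A$, neither has $\cO_{\bar Y}/\m_A\cO_{\bar Y}$.
As $V[1/f]$ is a field, $\bar Y\otimes_{A^+}V$ is flat over~$V$.
Its generic fibre is a projective line and its closed fibre is that of~$\bar Y$.
\end{proof}

\section{Tame motivic cohomology}\label{sec:cohomology}

\subsection{Syntomic complexes}

Let $\Z(n)$, $n\ge0$, be the motivic complexes on~$\Sm$.
They are $\A^1$-invariant Nisnevich sheaves, represented by a commutative algebra $\HZ$ in $\SH(B)$ (\cite{Spi18}).
Let $\Z_p(n)^\syn$ be the syntomic complexes of schemes (\cite{BL22}, \S\,8.4) and put $C(n)=\Z_p(n)^\syn/p$, a complex of \'etale sheaves.
We write $c=c_1(\cO(1))$ and need the following results.

\begin{itemize}
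\item[(M1)] There is a map of graded $E_\infty$-algebras $\Z(*)\to\Z_p(*)^\syn$ preserving first Chern classes.
It identifies $C(n)$ with the \'etale sheafification of $\Z/p(n)$, and $\Z/p(n)$ with $\tau^{\le n}R\varepsilon_*C(n)$, where $\varepsilon\colon X_\et\to X_{\mathrm{Nis}}$.
See \cite{BEM25}, which builds on \cite{GL00}, \cite{Gei04}, \cite{BM23} and the norm residue theorem.
In particular, $H^i_\et(-,C(n))$ is $\A^1$-invariant for $i\le n$.
\item[(M2)] For $n\ge1$ the classes $1$ and~$c$ give an isomorphism (\cite{BL22}, \S\,9.1)
\[
\RG_\et(X,C(n))\oplus\RG_\et(X,C(n-1))[-2]\cong\RG_\et(\P^1_X,C(n)).
\]
\item[(M3)] For $R=k$ we have $C(n)=\nu(n)[-n]$.
For $R=\cO_K$ let $j$ and~$i$ be the inclusions of the generic and the special fibre.
Then $j^*C(n)=\mu_p^{\otimes n}$.
The cone~$Q$ of $C(n)\to Rj_*\mu_p^{\otimes n}$ lies in degrees $\ge n$, and its $n$-th cohomology sheaf is $i_*\nu(n-1)$ (\cite{Gei04}, \cite{BM23}).
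\item[(M4)] If $X$ is proper over~$B$, with $p$-adic completion~$\hat X$, then
\[
\RG_\et(X,C(n))\cong\RG_\syn(\hat X,\Z_p(n))/p.
\]
Indeed, the fibre of the comparison map is $\RG_\et(X,j_!\mu_p^{\otimes n})$ (\cite{BL22}, \S\,8.4), which vanishes by proper base change.
\end{itemize}

By (T2) we may compute $\RG_t(X,\Z/p(n))$ on $\Spa(X,B)_t$.
Nisnevich coverings are tame, so (M1) gives
\begin{equation}\label{truncation}
\lambda^*\Z/p(n)=\tau^{\le n}R\alpha_*C(n).
\end{equation}
Fix a point $\xi=(A,A^+)$ of $\Spa(X,B)_t$.
For $\pi\colon Y\to X$ in~$\Sm$ put
\[
h^i(Y,n)=(R^i\pi_*\lambda^*\Z/p(n))_\xi,\qquad e^i(Y,n)=H^i_\et(Y_A,C(n)).
\]

\begin{lemma}\label{stalks}
\leavevmode
\begin{enumerate}
\item The map $h^i(Y,n)\to e^i(Y,n)$ is bijective for $i\le n$ and injective for $i=n+1$.
Moreover, $h^i(X,n)=0$ for $i>n$.
\item If $A^+$ has residue characteristic zero, the map is bijective for all~$i$.
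\item In the situation of Proposition~\ref{curves}, $h^i(Y,n)=0$ for $i>n+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The group $e^i(Y,n)$ is the stalk of $R^i\pi_*R\alpha_*C(n)$, so (1) follows from \eqref{truncation}.
In case (2), $\xi$ has a neighbourhood on which $p$ is invertible in~$\cO^+$.
Over this neighbourhood all \'etale coverings are tame and $C(n)=\mu_p^{\otimes n}$, so the truncation has no effect.
Part (3) follows from \eqref{truncation} and Proposition~\ref{curves}.
\end{proof}

\subsection{The projective line}

\begin{proposition}\label{P1}
For $X\in\Sm$ and $n\ge1$ the classes $1$ and~$c$ give an isomorphism
\[
\RG_t(X,\Z/p(n))\oplus\RG_t(X,\Z/p(n-1))[-2]\cong\RG_t(\P^1_X,\Z/p(n)).
\]
\end{proposition}

\begin{proof}
Put $Y=\P^1_X$.
It suffices to show that
\[
h^i(X,n)\oplus h^{i-2}(X,n-1)\longrightarrow h^i(Y,n)
\]
is bijective for all $\xi$ and~$i$.
By (M2) and Lemma~\ref{stalks} this holds in residue characteristic zero, and it always holds for $i\le n$.
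Let the residue characteristic be~$p$.
For $i>n+1$ both sides vanish.

For $i=n+1$ the source is $e^{n-1}(X,n-1)$.
By (M2) it maps isomorphically onto the kernel of $\infty^*\colon e^{n+1}(Y,n)\to e^{n+1}(X,n)$.
The target is a subgroup of $e^{n+1}(Y,n)$, and it is contained in this kernel because $h^{n+1}(X,n)=0$.
\end{proof}

\subsection{The affine line}

We begin at the generic points of the fibres.

\begin{lemma}\label{A1_generic}
Suppose that the closed point of $\Spec A$ maps to a generic point of a fibre of $X\to B$.
Then $h^i(X,n)\to h^i(\A^1_X,n)$ is bijective for all~$i$.
\end{lemma}

\begin{proof}
Put $Y=\A^1_X$.
The ring $A$ is a field or a discrete valuation ring.
If $A^+$ has residue characteristic zero, we use Lemma~\ref{stalks}\,(2) and homotopy invariance for $\mu_p^{\otimes n}$.
Otherwise (M1) and Lemma~\ref{stalks} settle all degrees except $n+1$.
It remains to show that every $a\in h^{n+1}(Y,n)\subseteq e^{n+1}(Y,n)$ vanishes.
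The restriction of~$a$ to the zero section lies in $h^{n+1}(X,n)=0$.
It therefore suffices to show that $a$ comes from $e^{n+1}(X,n)$.

Let $R=\cO_K$.
By (M3) there is an exact sequence
\[
H^0(\A^1_{A\otimes_Rk},\nu(n-1))\longrightarrow e^{n+1}(Y,n)\longrightarrow H^{n+1}_\et(\A^1_{A[1/p]},\mu_p^{\otimes n}).
\]
The zero section splits off the corresponding sequence for $\Spec A$.
In the complementary summand the outer terms vanish by homotopy invariance.
Hence $e^{n+1}(Y,n)=e^{n+1}(X,n)$.

Let $R=k$.
Then $A$ is a field and $a\in H^1(\Spa(\A^1_A,A^+)_t,\nu(n))$, so $a$ is killed by a tame covering.
The valuation at infinity, trivial on~$A$, is a point of $\Spa(\A^1_A,A^+)$.
Let $L$ be the fraction field of the strict henselization of $\P^1_A$ at~$\infty$.
Then $a$ dies in a finite tame extension of~$L$.
Its degree is prime to~$p$, so $a$ dies in~$L$.
Thus $a$ lies in $H^1_\et(\P^1_A,j_*\nu(n))$, where now $j\colon\A^1_A\to\P^1_A$.
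Consider the residue sequence
\[
0\longrightarrow\nu(n)\longrightarrow j_*\nu(n)\longrightarrow\infty_*\nu(n-1)\longrightarrow0.
\]
Its connecting maps are, up to sign, the cup products with~$c$.
By (M2) we conclude that $H^1_\et(\P^1_A,j_*\nu(n))=H^1_\et(A,\nu(n))$.
\end{proof}

We will use the presentation lemma in the following form (\cite{CHK97}, Theorem~3.1.1, and \cite{SS18}, Theorem~2.4).
Let $X$ be smooth over an infinite field, or over a henselian discrete valuation ring with infinite residue field.
Let $Z\subseteq X$ be closed and nowhere dense in each fibre, and let $x\in Z$.
Then there are a Nisnevich neighbourhood $X'$ of~$x$, a smooth scheme~$W$, and an \'etale map $X'\to\A^1_W$ with the following property.
The scheme $Z'=Z\times_XX'$ is finite over~$W$, embeds as a closed subscheme of~$\A^1_W$, and is the full preimage of its image.

\begin{proposition}\label{A1}
For $X\in\Sm$ and $n\ge0$ we have $\RG_t(X,\Z/p(n))\cong\RG_t(\A^1_X,\Z/p(n))$.
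\end{proposition}

\begin{proof}
By Proposition~\ref{P1} the case $n=0$ follows from the case $n=1$, so let $n\ge1$.
Let $N(X)$ be the fibre of the restriction to the zero section, a direct summand of $\RG_t(\A^1_X,\Z/p(n))$.
As $N$ satisfies tame hyperdescent, it suffices to show that each class $a\in H^iN(X)$ dies on a tame covering.

We may assume that $X$ is connected and that its special fibre is connected or empty.
Let $\eta$ be the generic point of the special fibre, or of~$X$ if this fibre is empty.
By (T1), the colimit of $N(U)$ over the open neighbourhoods~$U$ of~$\eta$ is the cohomology of a complex on $\Spa(\cO_{X,\eta},B)_t$.
Its stalks vanish by Lemma~\ref{A1_generic}.
So $a$ comes from a class with support in a closed subset~$Z$ that is nowhere dense in each fibre.

Let $x\in Z$.
We apply the presentation lemma over the strict henselization of~$R$ and descend to a finite \'etale $R$-algebra~$R'$.
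This gives $X'\to\A^1_W$ as above, where $X'$ is a Nisnevich neighbourhood of a point of $X_{R'}$ over~$x$.
Since $Z'$ is closed in $\P^1_W$, excision shows that $a|_{X'}$ is the pullback of a class $b\in H^iN(\P^1_W)$ that vanishes outside~$Z'$.
In particular $\infty^*b=0$.
By Proposition~\ref{P1}, applied to $\A^1\times W$, the class~$b$ is a multiple of~$c$.
It therefore vanishes in $H^iN(\A^1_W)$, and $a|_{X'}=0$.

The extension $R'/R$ is unramified at every valuation over~$R$.
Hence $X\setminus Z$ and the schemes~$X'$, for all $x\in Z$, form a tame covering of~$X$.
\end{proof}

\section{Tame motives}\label{sec:motives}

We regard an object of $\SH(B)$ as a $\P^1$-spectrum whose levels are sheaves of spectra on~$\Sm$.
Let $\SH_t(B)$ be the full subcategory of objects whose levels satisfy tame hyperdescent.
It is a symmetric monoidal localization of $\SH(B)$.

\begin{definition}\label{def:DM}
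The category $\DM_t(R)$ of \emph{tame motives} is the category of modules over the image of $\HZ$ in $\SH_t(B)$.
We put $\cD=\DM_t(R)^\wedge_p$ and write $\Z_p$ for its unit and $M(X)\in\cD$ for the motive of $X\in\Sm$.
The objects $M(X)(n)$, with $X$ smooth and projective over~$B$ and $n\in\Z$, generate a thick subcategory~$\cT$ and a localizing subcategory $\cD^\proj$.
\end{definition}

If $X$ is smooth and projective of relative dimension~$d$, then $M(X)$ is dualizable with dual $M(X)(-d)[-2d]$, by Atiyah duality and the orientation of~$\HZ$.
So $\cT$ is closed under tensor products and duals.
Let $\mathbf H$ be the commutative algebra in $\SH(B)$ underlying the unit of~$\cD$.

\begin{proposition}\label{unit}
The map $\HZ/p^m\to\mathbf H/p^m$ is the levelwise tame hypersheafification.
Thus, for $X\in\Sm$ and $n\ge0$,
\[
\Hom_\cD(M(X),\Z_p(n))/p^m\cong\RG_t(X,\Z/p^m(n)).
\]
\end{proposition}

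\begin{proof}
By d\'evissage we may take $m=1$.
Hypersheafifying the levels of $\HZ/p$ gives a prespectrum with levels $\RG_t(-,\Z/p(n))[2n]$, whose bonding maps are the products with~$c$.
It has the same image in $\SH_t(B)$ as $\HZ/p$.
By Propositions~\ref{P1} and~\ref{A1} it already is an object of $\SH_t(B)$.
\end{proof}

Theorem~\ref{intro:coh} follows from this and the Gysin triangle for $\HZ$-modules.

\begin{lemma}\label{compact}
The objects $M(X)(n)/p$ are compact in~$\cD$.
\end{lemma}

\begin{proof}
Let $(N_i)$ be a family in~$\cD$.
The sum of the $N_i/p$ in $\SH(B)$ is computed sectionwise, and we have to show that its levels satisfy tame hyperdescent.
Their tame homotopy sheaves are killed by~$p^2$.
By Corollary~\ref{finite_cd}, the descent spectral sequence computing the hypersheafification on a given $U\in\Sm$ converges and has a bounded number of columns.
By (T1) it commutes with direct sums.
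\end{proof}

\begin{lemma}\label{resolution}
Let $R=k$ and suppose that every finitely generated field over~$k$ has a smooth projective model.
Then $\cD^\proj=\cD$.
\end{lemma}

\begin{proof}
We show that $M(X)\in\cD^\proj$ for connected $X\in\Sm$, by induction on the dimension.
For a dense open $U\subseteq X$, stratify $X\setminus U$ by smooth schemes.
The Gysin triangles show that the cone of $M(U)\to M(X)$ lies in $\cD^\proj$.
So the claim only depends on the function field, and we may take $X$ projective.
\end{proof}

\begin{remark}
Under the same hypothesis, $\HZ$-modules are equivalent to Voevodsky's motives by the argument of \cite{RO08}.
Then $\DM_t(k)$ is the category defined with transfers in \cite{Mer24}.
\end{remark}

\section{The syntomic realization}\label{sec:realization}

\subsection{Setup}

We recall what we need about $F$-gauges from \cite{Bha22}, Chapters~3--6.
Let $(\mathfrak S,(d))$ be the prism $(W(k),(p))$ if $R=k$.
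If $R=\cO_K$, let it be the Breuil--Kisin prism, with $\mathfrak S=W(k)[[x]]$ and $d$ the Eisenstein polynomial of a uniformizer~$\varpi$.

\begin{itemize}
\item[(F1)] The formal stack $R^\Syn$ is obtained from the Nygaard stack $R^\Nyg$ by identifying two disjoint open copies $j_{dR},j_{HT}\colon R^\Delta\to R^\Nyg$ of the prismatization.
For $N\in D(R^\Syn)$ we thus have
\begin{equation}\label{gluing}
\RG(R^\Syn,N)=\fib\bigl(j_{dR}^*-j_{HT}^*\colon\RG(R^\Nyg,N)\to\RG(R^\Delta,N)\bigr).
\end{equation}
\item[(F2)] There is an affine faithfully flat \emph{chart}, functorial in the prism,
\[
\rho\colon\bigl[\Spf\bigl(\mathfrak S[u,t]/(ut-d)\bigr)/\G_m\bigr]\longrightarrow R^\Nyg,\qquad\deg u=1,\quad\deg t=-1,
\]
where the topology is $(p,d)$-adic (\cite{Bha22}, \S\,5.5).
It is an isomorphism for $R=k$.
The preimages of $j_{dR}$ and $j_{HT}$ are $t\ne0$ and $u\ne0$.
The element $t$ comes from a section of a line bundle on~$R^\Nyg$, and the Breuil--Kisin twist $\cO\{1\}$ pulls back to the shift of the grading by one.
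\item[(F3)] For $X\in\Sm$ let $\cH(X)$ be the derived direct image of~$\cO$ under $\hat X^\Syn\to R^\Syn$.
It is a commutative algebra, compatible with base change in~$R$, and there are multiplicative identifications
\[
\RG(R^\Syn,\cH(X)\{n\})=\RG_\syn(\hat X,\Z_p(n)).
\]
On the locus $t=0$ of the chart, $\cH(X)$ is the Rees complex of the conjugate filtration on Hodge--Tate cohomology.
Up to twist, the graded pieces are $\RG(\hat X,\Omega^i_{X/R})[-i]$.
\end{itemize}

Pullback to the locus $t=0$ of the chart is conservative on $D(R^\Syn)$.
Indeed, if $N$ vanishes there, then $j_{HT}^*N=0$ by completeness, so $N$ also vanishes on $t\ne0$.
By (F3), $\cH$ therefore inherits from Hodge cohomology the K\"unneth formula, Nisnevich excision, excision for smooth blowups, and the isomorphism $\cH(\P^1)\cong\cO\oplus\cO\{-1\}[-2]$ given by~$c$.
We put $\cP=\Perf(R^\Syn)$.

\subsection{Full faithfulness}

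The functor $\cH$ is not $\A^1$-invariant, so we work in the category $\MS(B)$ of \cite{AHI24}, \cite{AHI25}.
It is obtained from Nisnevich sheaves of spectra on~$\Sm$ by imposing excision for smooth blowups and inverting $(\P^1,\infty)$ for the tensor product.
Its objects are symmetric $\P^1$-spectra, and the $\A^1$-invariant ones form the symmetric monoidal localization $\SH(B)$.
We use the main theorem of \cite{AHI24}: smooth projective $B$-schemes are dualizable in $\MS(B)$.

\begin{proposition}\label{realization}
There is a fully faithful, exact, symmetric monoidal functor $r\colon\cT\to\cP$ with $r(\Z_p(1))=\cO\{1\}$ and $r(M(X)^\vee)=\cH(X)$.
\end{proposition}

\begin{proof}
Let $\cC\subseteq D(R^\Syn)$ be the smallest thick subcategory that is closed under tensor products and contains $\cP$ and all $\cH(X)$.
By the properties just listed, $\cH\colon\Sm\to\cC^{\mathrm{op}}$ extends to a colimit preserving symmetric monoidal functor
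\[
\MS(B)\longrightarrow\Ind(\cC^{\mathrm{op}}).
\]
In particular $\cH(X)$ is dualizable, hence perfect, for projective~$X$.
The right adjoint sends the unit to a commutative algebra~$\mathbf S$.
By (F3) its levels are $X\mapsto\RG_\syn(\hat X,\Z_p(n))[2n]$, its multiplication is the cup product, and its bonding maps are given by~$c$.
The algebra $\HZ$ arises in the same way from $\Z(*)[2*]$ and~$c$.
So (M1) provides a map of commutative algebras $\HZ\to\mathbf S$.

Consider the symmetric monoidal localization of $\MS(B)$ that imposes tame hyperdescent and $p$-completeness.
The object $\mathbf S$ is local, since it is $p$-complete and its levels modulo~$p$ are cohomologically bounded below \'etale sheaves.
The map $\HZ\to\mathbf H$ is a local equivalence by Proposition~\ref{unit}.
Hence we obtain a map of commutative algebras $\mathbf H\to\mathbf S$, and with it symmetric monoidal functors
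\[
\cD\overset{a}{\longleftarrow}\Mod_{\mathbf H}(\MS(B))\overset{b}{\longrightarrow}\Ind(\cC^{\mathrm{op}}).
\]
For every $P\in\MS(B)$, adjunction gives
\begin{equation}\label{adjunction}
\Hom(a(\mathbf H\otimes P),\mathbf 1)=\Hom(P,\mathbf H),\qquad
\Hom(b(\mathbf H\otimes P),\mathbf 1)=\Hom(P,\mathbf S).
\end{equation}
The first formula shows that $a$ is fully faithful on the thick subcategory generated by all $\mathbf H\otimes P$ with $P$ dualizable.
Let $\cT'$ be the thick subcategory generated by the Tate twists of the modules $\mathbf H\otimes\Sigma^\infty X_+$, with $X$ smooth and projective.
Then $a\colon\cT'\to\cT$ is an equivalence, and $\cT'$ is closed under tensor products and duals because $\cT$ is.

To see that $b$ is fully faithful on~$\cT'$, it now suffices to consider maps from its generators to the unit.
Positive twists are summands of products with projective spaces, so we may restrict to twists by $-n$ with $n\ge0$.
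By \eqref{adjunction} we must compare the $n$-th levels of $\mathbf H$ and~$\mathbf S$ on a smooth projective~$X$.
Both are $p$-complete, and modulo~$p$ the map is a shift of
\[
\RG_t(X,\Z/p(n))\longrightarrow\RG_\et(X,C(n))\longrightarrow\RG_\syn(\hat X,\Z_p(n))/p .
\]
These maps are isomorphisms by (T3) and (M4).
We obtain a fully faithful functor $\cT\to\cP^{\mathrm{op}}$, and $r$ is its composition with duality.
\end{proof}

\section{$F$-gauges of geometric origin}\label{sec:generation}

Let $\cP_\geo\subseteq\cP$ be the image of~$r$.
It is a thick subcategory, closed under tensor products, twists and duals.
In this section we show that it generates $\Ind(\cP)$ after $p$-completion.

For $R=\cO_K$ we need three more facts.

\begin{itemize}
\item[(F4)] There is a section $v_1$ of $\cO\{p-1\}/p$ on $R^\Syn$ which on the chart equals $u^pt$, up to a unit (\cite{Bha22}, \S\,6.2).
\item[(F5)] The locus $t=0$ in $R^\Nyg$ is a quotient $[\A^1/(\G_a^\sharp\rtimes\G_m)]$ over $\Spf R$, where $\G_a^\sharp$ is the divided power additive group.
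Over this locus, $\rho$ is the projection from $[\A^1/\G_m]$.
See \cite{Bha22}, \S\,5.3 for $\Z_p$ and \cite{Pha24} for~$\cO_K$.
\item[(F6)] The \'etale realization modulo~$p$ is a symmetric monoidal functor $T$ from $\cP$ to $D^b(G_K,\F_p)$.
It sends $\cO\{1\}$ to $\mu_p$, and $\cH(X)$ to $\RG_\et(X_{\bar K},\F_p)$ for projective~$X$.
Moreover,
\[
\colim_{v_1}\RG(R^\Syn,P\{n(p-1)\})/p\cong\RG(G_K,T(P)).
\]
See \cite{Bha22}, Chapter~6.
By \eqref{gluing}, the left hand side is the cohomology of the Laurent $F$-crystal of $P/p$, so the formula is an instance of \cite{BS23}, Corollary~3.7.
\end{itemize}

Let $\cX\subseteq R^\Syn$, $\cY\subseteq R^\Nyg$ and $\cU\subseteq R^\Delta$ be the closed substacks defined by $p=0$ if $R=k$, and by $p=v_1=0$ if $R=\cO_K$.
Then $\cX$ is obtained from~$\cY$ by identifying two copies of~$\cU$, and \eqref{gluing} holds for these stacks.
The chart of~$\cY$ is given by a graded $k$-algebra of finite type in which $ut$ is nilpotent.

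\subsection{A supersingular elliptic curve}

We look for an object of geometric origin that is supported on $\cX\setminus\cU$.
It will come from a Frobenius endomorphism.
This endomorphism does not lift to~$\Z_p$, and the next lemma serves as a substitute.
We write $F$ for the absolute Frobenius.

\begin{lemma}\label{Frobenius}
Let $R=\Z_p$ and let $g$ be one of the natural maps $(\F_p^\Nyg)_{p=0}\to\cY$ and $(\F_p^\Syn)_{p=0}\to\cX$.
Then $g$ is surjective.
If $\cV$ is a vector bundle on the target and $s$ is a section of $g^*\cV$, then $F^{m*}s$ extends to a section of $F^{m*}\cV$ for large~$m$.
\end{lemma}

\begin{proof}
The chart of~$\cY$ is $\cY'=[\Spec(\F_p[u,t]/(u^pt))/\G_m]$, and its reduction is $(\F_p^\Nyg)_{p=0}$.
So $g$ is surjective.
The group $\G_a^\sharp$ has only one point in any field of characteristic~$p$.
By (F5), $\cY'\to\cY$ is therefore an equivalence on geometric points over $t=0$.
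This locus contains $j_{HT}(\cU)$, so $\cU$ has a single geometric point, without automorphisms.
The same is true of the open substack $t\ne0$ of~$\cY'$.
Hence $\cY'\to\cY$ is an equivalence on all geometric points.

Lift $s$ to a section over~$\cY'$.
All geometric points of $\cY'\times_\cY\cY'$ lie on the diagonal, so the two pullbacks of the lift agree at these points.
On a quasi-compact $\F_p$-stack, a section of a vector bundle that vanishes at all geometric points is killed by some $F^{m*}$.
After applying $F^{m*}$, the lift thus descends to~$\cY$.
In the case of~$\cX$, its two restrictions to~$\cU$ agree at the geometric point.
They become equal when we enlarge~$m$.
\end{proof}

Fix an elliptic curve $E$ over~$\F_p$ with $p+1$ rational points, which exists by Deuring's theorem.
Its Frobenius endomorphism~$\phi$ satisfies $\phi^2=-p$.
Let $\cE$ be a lift of~$E$ to~$\Z_p$.
Let $\cP_E\subseteq\Perf(\cX)$ be the thick subcategory generated by the restrictions of $\cH(\cE_R^j)\{n\}$, for $j\ge0$ and $n\in\Z$.

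\begin{lemma}\label{Koszul}
There is an object $\cK\in\cP_E$ whose support is $\cX\setminus\cU$.
\end{lemma}

\begin{proof}
By base change we may assume $R=\Z_p$.
The zero section and duality give a decomposition $\cH(\cE)=\cO\oplus\cM[-1]\oplus\cO\{-1\}[-2]$.
By (F3) and Nakayama's lemma, $\cM$ is a vector bundle, free on the chart with generators $e_0,e_1$ of degrees $0$ and~$1$.
The cup product identifies $\det\cM$ with $\cO\{-1\}$.

Over $\F_p^\Nyg$, where $ut=p$, we can write
\[
\phi(e_0)=a_0e_0+b_0te_1,\qquad\phi(e_1)=b_1ue_0+a_1e_1,\qquad a_i,b_i\in\Z_p .
\]
From $\phi^2=-p$ we get $a_i^2+pb_0b_1=-p$.
So $a_0,a_1$ are divisible by~$p$, and then $b_0,b_1$ are units.
Modulo~$p$, the section $\phi$ of $\End(\cM)$ thus vanishes exactly where $u=t=0$.
By Lemma~\ref{Frobenius} some $F^{m*}\End(\cM)$ has a section over~$\cX$ with zero set $\cX\setminus\cU$.
Let $\cK$ be its Koszul complex.

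The terms of~$\cK$ are obtained by applying algebraic representations of $\mathrm{GL}_2$ over~$\F_p$ to~$\cM$.
We claim that all such bundles lie in~$\cP_E$.
For $\Sym^j\cM\otimes(\det\cM)^n$ this follows by induction from the exact sequences
\[
0\longrightarrow\Sym^{j-1}\cM\otimes\det\cM\longrightarrow\Sym^j\cM\otimes\cM\longrightarrow\Sym^{j+1}\cM\longrightarrow0.
\]
The simple representation of highest weight $(j+n,n)$ embeds into $\Sym^j\otimes\det^n$, and the other composition factors belong to smaller values of~$j$.
A second induction on~$j$ proves the claim.
\end{proof}

\subsection{The Nygaard stack}

Consider a stack over~$R^\Nyg$.
We say that \emph{the twists generate} on it if the functors $N\mapsto\RG(N\{n\})$, $n\in\Z$, on its quasi-coherent complexes commute with colimits and are jointly conservative.

\begin{lemma}\label{thickening}
Let $R=\cO_K$ and let $\cW_a\subseteq R^\Nyg$ be defined by $p=t^a=0$.
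Then the twists generate on~$\cW_a$, and $\cW_a$ has quasi-coherent cohomological dimension at most one.
\end{lemma}

\begin{proof}
We construct an exact sequence
\begin{equation}\label{resolution_O}
0\longrightarrow\cO\longrightarrow\rho_*\cO\overset{\nabla}{\longrightarrow}\rho_*\cO\{-1\}\longrightarrow0
\end{equation}
on~$\cW_a$ such that $\colim_\nabla\rho_*\cO\{-j\}=0$.
For $a=1$, (F5) identifies $\rho_*\cO$ with the sheaf associated with the regular representation of~$\G_a^\sharp$.
We let $\nabla$ be the derivative on this divided power algebra.
It is surjective and locally nilpotent, and its kernel consists of the constants.

For any~$a$, a map $\rho_*\cO\to\rho_*\cO\{-1\}$ that kills~$\cO$ corresponds by adjunction to a homogeneous linear form on the graded module $\rho^*\rho_*\cO/\cO$.
This module is flat, being a direct summand of $\rho^*\rho_*\cO$.
It is graded free modulo the nilpotent element~$t$, hence graded free.
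So $\nabla$ lifts from $\cW_1$ to~$\cW_a$.
All sheaves involved are flat, so exactness and the vanishing of the colimit can be checked modulo~$t$.

For a complex~$N$ let $N_n$ be the part of degree~$n$ of $\rho^*N$.
By \eqref{resolution_O},
\[
\RG(\cW_a,N\{n\})=\fib(\nabla\colon N_n\to N_{n-1}),\qquad\colim_\nabla N_{n-j}=0.
\]
The first formula gives the bound and the compatibility with colimits.
If its left hand side vanishes for all~$n$, all maps $\nabla$ are isomorphisms.
The second formula then gives $N_n=0$ for all~$n$, so $N=0$.
\end{proof}

\begin{lemma}\label{twists}
The twists generate on $\cU$ and on~$\cY$.
\end{lemma}

\begin{proof}
For $R=k$ this is clear from (F2), so let $R=\cO_K$.
The map $j_{HT}\colon\cU\to\cW_1$ is an affine open immersion.
Hence both assertions of Lemma~\ref{thickening} hold for~$\cU$.

Let $N$ be a quasi-coherent sheaf on~$\cY$.
Then $N[1/t]$ is a direct image from~$\cU$, and the kernel and cokernel of $N\to N[1/t]$ are filtered colimits of sheaves on the~$\cW_a$.
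So $\cY$ has finite cohomological dimension, and $\RG(\cY,-)$ commutes with colimits.

Now let $N$ be a complex with $\RG(\cY,N\{n\})=0$ for all~$n$.
The line bundle of which $t$ is a section is defined over $\Z_p^\Nyg$ and is isomorphic to $\cO\{-1\}$ over~$\F_p^\Nyg$.
Applying Lemma~\ref{Frobenius} to this isomorphism, we find a power~$q$ of~$p$ such that $t^q$ is a section of $\cO\{-q\}$ on~$\cY$.
Then all twists of $N/t^q$ have vanishing cohomology.
As a complex on $R^\Nyg$, this cone is a direct image from~$\cW_q$, so it vanishes by Lemma~\ref{thickening}.
Thus $N=N[1/t]$ is a direct image from~$\cU$, and $N=0$.
\end{proof}

\begin{proposition}\label{reduced}
The functor $\RG(\cX,-)$ commutes with colimits.
If $N\in D(\cX)$ satisfies $\RG(\cX,P\otimes N)=0$ for all $P\in\cP_E$, then $N=0$.
\end{proposition}

\begin{proof}
The first assertion follows from \eqref{gluing} and Lemma~\ref{twists}.
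Let $\cK$ be as in Lemma~\ref{Koszul}.
It vanishes on~$\cU$, so
\[
\RG(\cY,\cK\otimes N\{n\})=\RG(\cX,\cK\otimes N\{n\})=0
\]
for all~$n$.
By Lemma~\ref{twists}, $\cK\otimes N=0$.
Over the noetherian ring of the chart, $\cK$ has the same support as the Koszul complex of $(u,t)$.
The two complexes therefore generate the same thick subcategory (\cite{Nee92}).
It follows that the local cohomology of~$N$ along $u=t=0$ vanishes.
With $N_0=N|_\cU$ this means
\[
N|_\cY\cong j_{dR*}N_0\oplus j_{HT*}N_0 .
\]
Now \eqref{gluing} gives $\RG(\cU,N_0\{n\})\cong\RG(\cX,N\{n\})=0$ for all~$n$.
By Lemma~\ref{twists} we get $N_0=0$, and hence $N=0$.
\end{proof}

\subsection{The generic fibre}

In mixed characteristic it remains to treat the part on which $v_1$ is invertible.

\begin{lemma}\label{Galois}
Let $R=\cO_K$ and let $N$ be a complex of discrete $\F_p[G_K]$-modules.
If $\RG(G_K,T(P)\otimes N)=0$ for all $P\in\cP_\geo$, then $N=0$.
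\end{lemma}

\begin{proof}
The group $G_K$ has $p$-cohomological dimension at most two, and its inertia group~$I$ at most one.
Let $K'/K$ be finite and unramified, and let $X$ be smooth and projective over~$\cO_{K'}$.
Then $X$ is also smooth and projective over~$\cO_K$.
By (F6) and Shapiro's lemma,
\[
\RG\bigl(G_{K'},\RG_\et(X_{\bar K},\mu_p^{\otimes n})\otimes N\bigr)=0,
\]
where $X_{\bar K}$ is formed over~$\cO_{K'}$.
Passing to the colimit over larger unramified extensions, we may replace $G_{K'}$ by~$I$.
The hypercohomology spectral sequence for~$I$ has two columns, so
\begin{equation}\label{invariants}
\bigl(H^j_\et(X_{\bar K},\mu_p^{\otimes n})\otimes H^i(N)\bigr)^I=0\qquad\text{for all }i,j,n.
\end{equation}

Suppose that $H^i(N)\ne0$.
The wild inertia group is pro-$p$, so it has nonzero invariants.
Hence $H^i(N)\otimes\bar\F_p$ contains a tame character of~$I$.
We write it as $\theta^{-j}$, where $j\ge1$ and $\theta\colon I\to\F_q^\times$ is the fundamental character for some power~$q$ of~$p$.
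Choose $K'$ whose residue field contains~$\F_q$.
By \cite{Ray74} there is an $\F_q$-vector space scheme~$G$ over~$\cO_{K'}$, with equation $y^q=\varpi y$, on whose $\bar K$-points $I$ acts through~$\theta$.
By \cite{BBM82}, Th\'eor\`eme~3.1.1, $G$ embeds into a projective abelian scheme~$\cA$.
Take for $X$ the $j$-th power of the dual abelian scheme.
Then
\[
G(\bar K)^{\otimes j}\subseteq\cA[p](\bar K)^{\otimes j}\subseteq H^j_\et(X_{\bar K},\mu_p^{\otimes j}).
\]
After extension of scalars to~$\bar\F_p$, the left hand side contains~$\theta^j$.
This contradicts \eqref{invariants}.
\end{proof}

\begin{proposition}\label{generation}
The functor $\Ind(\cP_\geo)^\wedge_p\to\Ind(\cP)^\wedge_p$ is an equivalence.
\end{proposition}

\begin{proof}
The functor is fully faithful and preserves colimits, so we have to show that its image generates.
Let $(N_i)$ be an ind-object of~$\cP$ and put
\[
\Phi(P)=\colim_i\RG(R^\Syn,P\otimes N_i)/p,\qquad P\in\cP.
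\]
Since $\cP_\geo$ is closed under duals, it suffices to prove that $\Phi=0$ if $\Phi$ vanishes on~$\cP_\geo$.

Put $N=\colim N_i|_\cX\in D(\cX)$.
By the first part of Proposition~\ref{reduced}, $\RG(\cX,P\otimes N)$ equals $\Phi(P)$ if $R=k$, and it equals the cone of $v_1\colon\Phi(P\{1-p\})\to\Phi(P)$ if $R=\cO_K$.
The second part gives $N=0$.
This settles the case $R=k$.
For $R=\cO_K$ it shows that $v_1$ is an isomorphism for every~$P$.
By (F6) we then have
\[
\Phi(P)=\RG\bigl(G_K,T(P)\otimes\colim_iT(N_i)\bigr),
\]
and the colimit vanishes by Lemma~\ref{Galois}.
\end{proof}

\section{The rigidity theorem}

\begin{theorem}\label{main}
There is a symmetric monoidal equivalence
\[
\Ind(\Perf(R^\Syn))^\wedge_p\simeq\cD^\proj
\]
under which $\cH(X)\{n\}$ corresponds to $M(X)^\vee(n)$, for $X$ smooth and projective over~$R$.
For $R=k$ the left hand side is $D(k^\Syn)$.
If moreover every finitely generated field over~$k$ has a smooth projective model, the right hand side is $\DM_t(k)^\wedge_p$.
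\end{theorem}

\begin{proof}
The inclusion of~$\cT$ extends to a colimit preserving symmetric monoidal functor $\Ind(\cT)^\wedge_p\to\cD$.
The objects $P/p$, $P\in\cT$, are compact generators of the source.
The functor is fully faithful on them, and their images are compact by Lemma~\ref{compact}.
So it is an equivalence onto $\cD^\proj$.
Propositions~\ref{realization} and~\ref{generation} give
\[
\cD^\proj\simeq\Ind(\cT)^\wedge_p\simeq\Ind(\cP_\geo)^\wedge_p\simeq\Ind(\cP)^\wedge_p .
\]
For $R=k$, Proposition~\ref{reduced} shows that the objects $P/p$, $P\in\cP$, are compact generators of the $p$-complete category $D(k^\Syn)$.
The same argument then identifies it with $\Ind(\cP)^\wedge_p$.
The last assertion is Lemma~\ref{resolution}.
\end{proof}

The following consequences need no hypothesis on resolution.

\begin{corollary}\label{consequences}
\leavevmode
\begin{enumerate}
\item Two smooth projective $R$-schemes have isomorphic $p$-complete tame motives if and only if their $F$-gauges are isomorphic.
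\item The functor $r$ identifies the objects of~$\cT$ killed by a power of~$p$ with the perfect $F$-gauges killed by a power of~$p$.
\item For a smooth projective variety $X$ over~$k$, the motive $M(X)/p^m$ lies in the thick subcategory generated by the Tate twists of the powers of the single curve~$E_k$.
\item The category of $G_K$-stable $\Z_p$-lattices in crystalline representations embeds fully faithfully into the homotopy category of $\DM_t(\cO_K)^\wedge_p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (1) follows from Proposition~\ref{realization}.
A perfect $F$-gauge killed by a power of~$p$ is compact in $\Ind(\cP)^\wedge_p$.
It therefore lies in the thick subcategory generated by the compact generators $P/p$, $P\in\cP_\geo$, which gives (2).
For $R=k$, Proposition~\ref{reduced} shows that the objects $\cH(E_k^j)\{n\}/p$ already generate, which gives (3).
Finally, $\cP\to\Ind(\cP)^\wedge_p$ is fully faithful because mapping spectra in~$\cP$ are $p$-complete.
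So (4) follows from the equivalence between crystalline lattices and reflexive coherent sheaves on $\cO_K^\Syn$ (\cite{Bha22}, \S\,6.6, based on \cite{BS23}).
\end{proof}

\begin{example}
Let $R=k$ and let $\delta$ be the graded module $W(k)[u,t]/(ut-p,u,t)=k$.
It vanishes on both copies of~$k^\Delta$, so it is a perfect $F$-gauge, and by Corollary~\ref{consequences}\,(2) it defines an object of~$\cT$.
This tame motive is nonzero although its crystalline realization vanishes.
Its endomorphism ring is the ground field~$k$.
For smooth projective~$X$, (F3) gives isomorphisms of abelian groups
\[
\pi_0\Hom_\cD\bigl(M(X),\delta(i)[i+j]\bigr)\cong H^j(X,\Omega^i_X).
\]
In \cite{Hue20} differential forms are brought in as a tool for studying the tame topology.
Here their cohomology is recovered from it.
\end{example}

\end{document}
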